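\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbf{P}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\mathrm{d}}
\DeclareMathOperator{\lo}{long}
\DeclareMathOperator{\cs}{sect}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Extremal behavior of nucleation times\\ and the critical window of bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

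\begin{document}
\maketitle

\begin{abstract}
Infect the sites of $\{1,\dots,n\}^d$ in random order, and let $\tau_n$ be the density at which two-neighbour bootstrap percolation first fills the box. The first order of $\tau_n$ is known in every dimension. We determine the size and the law of its fluctuations.

We treat $\tau_n$ as the minimum of a stationary field of scores, which record when a large droplet appears at a given site. Given an extreme score, the surplus of infected sites nearby obeys a law of large numbers. This fixes the rate at which the intensity of clusters of extreme scores grows, and the clusters converge to a Poisson process.

It follows that, for every $d\geq2$, the variable $\frac{d}{d-1}(\log n)(\tau_n/p_c-1)$, where $p_c$ is the median of $\tau_n$, converges to a reflected Gumbel law, together with all moments. The critical window therefore has width of exact order $(\log n)^{-d}$, with an explicit constant.

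\vspace{0.1cm}\noindent
\textbf{Keywords:} anchor; bootstrap percolation; critical window; extreme score; Gumbel law; Poisson convergence

\noindent
\textbf{MSC 2020:} Primary 60K35; Secondary 60G70; 60G55; 60C05
\end{abstract}

\section{Introduction}

In two-neighbour bootstrap percolation, the sites of $[n]^d=\{1,\dots,n\}^d$ are initially infected independently with probability $p$. Afterwards every site with at least two infected neighbours becomes infected. Under the standard coupling of all values of $p$, let $\tau_n$ be the smallest $p$ for which the whole box is eventually infected. Write $p_\alpha(n)$ for the $\alpha$-quantile of $\tau_n$, and $p_c(n)=p_{1/2}(n)$. Aizenman and Lebowitz \cite{AL} found the order of $p_c(n)$. Holroyd \cite{Hol} for $d=2$, and Balogh, Bollob\'as, Duminil-Copin and Morris \cite{BBM,BBDM} for $d\geq3$, proved that
\begin{equation}\label{eq:sharp}
  p_c(n)=\Big(\frac{\lambda_d+o(1)}{\log n}\Big)^{d-1}
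\end{equation}
with an explicit constant $\lambda_d\in(0,\infty)$, where $\lambda_2=\pi^2/18$. In the plane the next term has order $(\log n)^{-3/2}$, see Gravner and Holroyd \cite{GH} and Hartarsky and Morris \cite{HM}.

Much less is known about the \emph{critical window}, that is, the interval between $p_\eps(n)$ and $p_{1-\eps}(n)$. Balogh and Bollob\'as \cite{BB} deduced from the theorem of Friedgut and Kalai \cite{FK} that its width in the plane is $O(\log\log n/\log^2 n)$. Gravner and Holroyd \cite{GH} found the order of the window when $p$ is fixed and $n$ varies, and raised the question whether the window in $p$ has order $(\log n)^{-2}$. We are not aware of an answer, or of a limit law for $\tau_n$ in any dimension $d\geq2$. Expansions of $p_c(n)$ do not help directly, since their error terms are much larger than the window.

Here we settle the problem in all dimensions. Theorem~\ref{thm:bootstrap} states that, for every $d\geq2$ and $t\in\R$,
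\begin{equation}\label{eq:intro}
  \lim_{n\to\infty}\pr\Big(\tau_n\leq p_c(n)\Big(1+\frac{(d-1)\,t}{d\log n}\Big)\Big)=1-2^{-e^{t}},
\end{equation}
and that all moments converge as well. In the plane this gives
\[
  p_{1-\eps}(n)-p_\eps(n)\sim\frac{\pi^2}{36\log^2n}\,\log\frac{\log\eps}{\log(1-\eps)},\qquad 0<\eps<1/2 .
\]

Our approach resembles, and takes its anchors and terminology from, the scheme that Basrak, Molchanov and Planini\'c \cite{BMP} developed for extremes of marked point processes. One conditions on an extreme score at the origin, derives regular variation of the tail from the behavior of the surrounding configuration, and counts each cluster of extreme scores once by means of an anchor (see also \cite{BP}). This makes rigorous the clumping heuristic of Aldous \cite{Aldous}. For bootstrap percolation, the picture of rare and nearly independent droplets goes back to \cite{AL}. Our score field changes with $n$, so the theorems of \cite{BMP} do not apply as stated, and we prove what we need directly.

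The main difficulty is regular variation. Relation \eqref{eq:sharp} gives only the leading order of the logarithm of the probability of a droplet, whereas \eqref{eq:intro} requires the derivative of this logarithm. The derivative equals the mean surplus of infected sites around a droplet, and we show that this surplus is concentrated. In the core of the droplet we use exponential tilting, as in the G\"artner--Ellis theorem \cite[Section~2.3]{DZ}. Outside the core we use that further growth is so likely that it cannot bias the configuration. The argument needs the number of infected sites in a critical droplet to be comparable to the logarithm of its inverse probability. It therefore does not cover the $r$-neighbour models with $r\geq3$.

Section~\ref{sec:scores} introduces droplet families, their scores and three assumptions. Section~\ref{sec:tail} describes the configuration around an extreme score. Section~\ref{sec:poisson} defines anchors, establishes regular variation and states the general Poisson limit, Theorem~\ref{thm:main}, whose proof is deferred to Section~\ref{sec:proof}. In Section~\ref{sec:bootstrap} we verify the assumptions for bootstrap percolation and prove \eqref{eq:intro}.

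We begin with a model in which everything can be computed.

\begin{example}\label{ex:simple}
Let $D_m$ be the event that each layer $\{s\}\times[s]^{d-1}$, $1\leq s\leq m$, contains an initially infected site. Its probability is $q_m(p)=\prod_{s\leq m}(1-(1-p)^{s^{d-1}})$. Put $\ell=p^{-1/(d-1)}$ and $I=-\int_0^\infty\log(1-e^{-z^{d-1}})\,\dx z$. If $p\to0$ and $m/\ell\to\infty$, then Riemann sums and an integration by parts give
\[
  \log q_m(p)\sim-I\ell,\qquad p\,\frac{\dx}{\dx p}\log q_m(p)\sim\frac{I\ell}{d-1}.
\]
So a relative change of $p$ of order $1/\ell$ changes $q_m(p)$ by a constant factor. Here the second relation comes from the product formula. We shall derive it from the first relation and two qualitative properties, which remain available when there is no formula.
\end{example}

\section{Droplets and scores}\label{sec:scores}

\subsection{Basic definitions}

Fix $d\geq2$. For $r\geq1$ let $Q_r(x)=\{y\in\Z^d:\|y-x\|_\infty\leq r\}$ and $Q_r=Q_r(0)$, so that $|Q_r|\leq(3r)^d$. Let $(U_x)_{x\in\Z^d}$ be i.i.d.\ uniform labels in $[0,1]$, and let $\omega_p=\{x:U_x\leq p\}$ be the set of initially infected sites at density $p$. The \emph{surplus} of a finite set $S$ is
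\[
  Y_p(S)=|\omega_p\cap S|-p|S|.
\]
Throughout,
\[
  \ell=\ell(p)=p^{-1/(d-1)},\qquad\text{so that}\quad p\ell^d=\ell .
\]
A pair $(p,L)$ is \emph{admissible} if $\frac12\leq L/(\ell\log^2\ell)\leq2$. Statements about small $p$, or about $p\to0$, are uniform over admissible $L$. A quantity is \emph{negligible} if it is $O(\ell^{-K})$ for every $K$. The letters $c,C$ denote positive constants that do not depend on $p$, $L$ or $n$.

\begin{lemma}\label{lem:tilt}
Let $D$ be an event which depends only on the sites of a finite set $S$. For $|t|\leq1$ put $p_t=pe^t/(1-p+pe^t)$. Then
\[
  \ex\big[e^{tY_p(S)};\,\omega_p\in D\big]\leq e^{p|S|t^2}\,\pr(\omega_{p_t}\in D).
\]
\end{lemma}

\begin{proof}
The left-hand side equals $e^{-tp|S|}(1-p+pe^t)^{|S|}\,\pr(\omega_{p_t}\in D)$. Now use $1+u\leq e^u$ and $e^t-1-t\leq t^2$.
\end{proof}

\subsection{A general construction of scores}

\begin{definition}
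A \emph{droplet family} is a collection $(D_m)_{m\geq1}$ of increasing events for subsets of $\Z^d$, indexed by real $m$, such that $D_m$ depends only on the sites of $Q_{3m}$. We write $D_m(x)$ for the translate of $D_m$ by $x$, and $q_m(p)=\pr(\omega_p\in D_m)$. Given $L$, the \emph{score} of $x\in\Z^d$ is
\[
  \xi(x)=\min\{p:\omega_p\in D_L(x)\}.
\]
\end{definition}

The scores form a stationary field, and the extreme scores are the small ones. We have $\pr(\xi(x)\leq p)=q_L(p)$. Since $\xi(x)$ is a function of the labels in $Q_{3L}(x)$, the scores $\xi(x)$ and $\xi(y)$ are independent when $\|x-y\|_\infty>6L$.

\subsection{Assumptions}

\begin{hypothesis}[\textbf{on nesting}]\label{as:nest}
If $\omega\in D_L$ and $1\leq m_0\leq\dots\leq m_J\leq L$, then there is an $x\in Q_{3L}$ such that $\omega\in D_{m_j}(x)$ for all $j$.
\end{hypothesis}

\begin{hypothesis}[\textbf{on the logarithmic rate}]\label{as:rate}
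There is a $\lambda>0$ such that $\log q_L(p)=-(d\lambda+o(1))\ell$ as $p\to0$, for admissible $(p,L)$.
\end{hypothesis}

\begin{hypothesis}[\textbf{on the cost of growth}]\label{as:growth}
There are constants $B_0,C_0\geq1$ and a nonincreasing function $\psi:[1,\infty)\to(0,\infty)$, with $b^{d+2}\psi(b)\to0$ as $b\to\infty$, such that
\[
  q_m(p)\leq\ell^{C_0}e^{\ell\psi(m/\ell)}\,q_L(p),\qquad B_0\ell\leq m\leq L,
\]
for admissible $(p,L)$ with $p$ small.
\end{hypothesis}

The first assumption says that a large droplet contains smaller ones around a common site. The third says that almost all of the cost is paid on the scale $\ell$. In Sections~\ref{sec:tail}, \ref{sec:poisson} and \ref{sec:proof} all three are in force, and we put
\[
  \kappa=\frac{d\lambda}{d-1}.
\]

\begin{example}[continuation of Example~\ref{ex:simple}]
Assumption~\ref{as:nest} holds with $x=0$, and Assumption~\ref{as:rate} holds with $d\lambda=I$. For $\ell\leq m\leq L$ we have $q_m(p)/q_L(p)\leq\exp(2\sum_{s>m}e^{-s/\ell})$. Hence Assumption~\ref{as:growth} holds with $\psi(b)=4e^{-b}$.
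\end{example}

\section{The configuration around an extreme score}\label{sec:tail}

We need only one feature of the configuration conditioned on an extreme score, namely its surplus. We need it, however, outside an event of very small conditional probability.

\begin{theorem}\label{thm:surplus}
For every $\delta>0$ and all admissible $(p,L)$ with $p$ small enough,
\[
  \pr\big(|Y_p(Q_{9L})-\kappa\ell|>\delta\ell\;\big|\;\xi(0)\leq p\big)\leq e^{-\sqrt\ell}.
\]
\end{theorem}

\begin{proof}
Put $C_1=27^d$. Fix $B\geq\max(2B_0,2/\delta)$ so large that
\begin{equation}\label{eq:B}
  \psi(b/2)\leq\frac{1}{16C_1b^{d+2}}\qquad\text{for all }b\geq B.
\end{equation}
For $j\geq0$ define
\[
  b_j=2^jB,\qquad m_j=b_j\ell,\qquad t_j=\frac1{2C_1b_j^{d+1}},\qquad \eta_j=\frac1{4C_1b_j^{d+2}} .
\]
Then
\begin{equation}\label{eq:eta}
  t_j/b_j-C_1b_j^dt_j^2=\eta_j,\qquad \psi(b_j/2)\leq\eta_j/4 .
\end{equation}
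Let $J$ be the largest index with $m_J\leq L$. For $x\in Q_{3L}$, partition $Q_{9L}$ into a core and shells:
\begin{gather*}
  S_0=Q_{3m_0}(x),\qquad S_{J+1}=Q_{9L}\setminus Q_{3m_J}(x),\\
  S_j=Q_{3m_j}(x)\setminus Q_{3m_{j-1}}(x),\quad 1\leq j\leq J .
\end{gather*}
Since $L<m_{J+1}$, we have $p|S_j|\leq C_1b_j^d\ell$ for all $0\leq j\leq J+1$. Consider the events
\begin{align*}
  E_0(x)&=\{\omega_p\in D_{m_0}(x),\ |Y_p(S_0)-\kappa\ell|>\ell/b_0\},\\
  E_j(x)&=\{\omega_p\in D_{m_{j-1}}(x),\ |Y_p(S_j)|>\ell/b_j\},\qquad 1\leq j\leq J+1 .
\end{align*}
Note that $\sum_j1/b_j\leq\delta$. By Assumption~\ref{as:nest}, if $\xi(0)\leq p$ and $|Y_p(Q_{9L})-\kappa\ell|>\delta\ell$, then $E_j(x)$ occurs for some $x\in Q_{3L}$ and some $j$.

\emph{The shells.} Let $j\geq1$. Markov's inequality, Lemma~\ref{lem:tilt} with $t=\pm t_j$ and the sure event, and \eqref{eq:eta} give
\[
  \pr(|Y_p(S_j)|>\ell/b_j)\leq2e^{-\eta_j\ell}.
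\]
The event $D_{m_{j-1}}(x)$ does not depend on the sites of $S_j$. By independence and Assumption~\ref{as:growth},
\begin{equation}\label{eq:shell}
  \pr(E_j(x))\leq2\ell^{C_0}e^{\ell\psi(b_j/2)-\eta_j\ell}q_L(p)\leq2\ell^{C_0}e^{-\eta_j\ell/2}q_L(p).
\end{equation}

\emph{The core.} Let $t=\sigma t_0$ with $\sigma\in\{-1,1\}$, and let $\ell'=\ell(p_t)$. Then
\[
  \ell'=(e^{-t/(d-1)}+o(1))\ell\geq\Big(1-\frac t{d-1}+o(1)\Big)\ell,
\]
and $\ell'\leq2\ell$ for small $p$. In particular $m_0/\ell'\geq B/2\geq B_0$. Applying Assumptions~\ref{as:rate} and \ref{as:growth} to the admissible pair $(p_t,\ell'\log^2\ell')$, we obtain
\[
  \log q_{m_0}(p_t)\leq-d\lambda\ell'+\ell'\psi(B/2)+o(\ell)\leq-\big(d\lambda-\kappa t-\eta_0/2\big)\ell+o(\ell).
\]
If $\sigma(Y_p(S_0)-\kappa\ell)>\ell/b_0$, then $tY_p(S_0)>t\kappa\ell+t_0\ell/b_0$. So Markov's inequality, Lemma~\ref{lem:tilt} and \eqref{eq:eta} yield
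\begin{align*}
  \pr\big(\omega_p\in D_{m_0}(x),\ \sigma(Y_p(S_0)-\kappa\ell)>\ell/b_0\big)
  &\leq e^{-t\kappa\ell-\eta_0\ell}\,q_{m_0}(p_t)\\
  &\leq e^{-d\lambda\ell-\eta_0\ell/2+o(\ell)} .
\end{align*}
Summing over $\sigma$ and using Assumption~\ref{as:rate} at $p$, we get, for small $p$,
\begin{equation}\label{eq:core}
  \pr(E_0(x))\leq e^{-\eta_0\ell/4}q_L(p).
\end{equation}

Finally, $b_{J+1}\leq4\log^2\ell$, so that $\eta_j\geq c(\log\ell)^{-2d-4}$ for all $j\leq J+1$. There are at most $\ell^C$ pairs $(x,j)$. By \eqref{eq:shell} and \eqref{eq:core}, the conditional probability in the statement is at most $\ell^C\exp(-c\ell(\log\ell)^{-2d-4})$, which is less than $e^{-\sqrt\ell}$ for small $p$.
\end{proof}

\begin{remark}
A single tilt of the whole cube $Q_{9L}$ would not suffice. This cube contains about $\ell\log^{2d}\ell$ infected sites, so a deviation of $\delta\ell$ in its surplus costs only $o(\ell)$ in the exponent. That is below the precision of Assumption~\ref{as:rate}.
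\end{remark}

\section{Poisson approximation for extremal clusters}\label{sec:poisson}

\subsection{Anchors and regular variation}

One droplet gives an extreme score to many sites. To count it once, we use the analogue for minima of the first maximum anchor in \cite{BMP}. Order the pairs $(\xi(y),y)$ lexicographically. A site $x$ is an \emph{anchor} if its pair is the smallest among those of all $y\in Q_{6L}(x)$. The intensity of clusters at level $p$ is
\[
  \theta(p)=\theta_L(p)=\pr(0\text{ is an anchor},\ \xi(0)\leq p).
\]
The ratio $\theta(p)/q_L(p)$ plays the role of the extremal index. A crude lower bound on it will be enough.

\begin{lemma}\label{lem:anchor}
Let $(p,L)$ be admissible, with $p$ small.
\begin{itemize}
\item[(i)] Whether $x$ is an anchor is determined by the labels in $Q_{9L}(x)$. Distinct anchors $x,y$ satisfy $\|x-y\|_\infty>6L$.
\item[(ii)] The probability that $\xi(x)\leq p$, while $Q_{6L}(x)$ contains no anchor with score at most $p$, does not exceed $|Q_{12L}|\,q_L(p)^2$.
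\item[(iii)] $q_L(p)/(2|Q_{6L}|)\leq\theta(p)\leq q_L(p)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the definition. For (ii), suppose that $\xi(x)\leq p$, and let $y$ have the smallest pair in $Q_{12L}(x)$. Then $\xi(y)\leq p$. If $y\in Q_{6L}(x)$, then $y$ is an anchor. Otherwise $y$ belongs to $Q_{12L}(x)\setminus Q_{6L}(x)$, and the score of each site of this set is independent of $\xi(x)$. A union bound gives (ii). By stationarity,
\[
  q_L(p)\leq|Q_{6L}|\,\theta(p)+|Q_{12L}|\,q_L(p)^2 .
\]
Since $|Q_{12L}|q_L(p)\to0$ by Assumption~\ref{as:rate}, (iii) follows.
\end{proof}

\begin{proposition}\label{prop:rv}
For fixed $L$, the function $\theta_L$ is a nondecreasing polynomial on $[0,1]$. For admissible $(p,L)$,
\[
  \frac{p\,\theta_L'(p)}{\theta_L(p)}=(\kappa+o(1))\,\ell\qquad\text{as }p\to0 .
\]
\end{proposition}

\begin{proof}
Let $A_p=\{0\text{ is an anchor},\ \xi(0)\leq p\}$, which increases with $p$, and let $W=Q_{9L}$. Reveal the sites of $\omega_p\cap W$ in the order of their labels. For $y\in Q_{6L}$, the score $\xi(y)$ is at most $p$ exactly when $D_L(y)$ occurs at some step, and it then equals the label revealed at the first such step. Hence $A_p$ is determined by the set $\omega_p\cap W$ and the order of its labels, by a rule that does not involve $p$. Given the set, this order is uniform. Therefore
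\[
  \theta_L(p)=\sum_{S\subset W}\varphi(S)\,p^{|S|}(1-p)^{|W|-|S|}
\]
for a function $\varphi$ which does not depend on $p$. Differentiation gives
\[
  p(1-p)\,\frac{\theta_L'(p)}{\theta_L(p)}=\ex\big[Y_p(W)\,\big|\,A_p\big].
\]
Now $|Y_p(W)|\leq|W|$ and $A_p\subset\{\xi(0)\leq p\}$. By Theorem~\ref{thm:surplus} and Lemma~\ref{lem:anchor}(iii), for every $\delta>0$ and small $p$,
\[
  \ex\big[|Y_p(W)-\kappa\ell|\,\big|\,A_p\big]\leq\delta\ell+(|W|+\kappa\ell)\cdot2|Q_{6L}|\,e^{-\sqrt\ell}=\delta\ell+o(1).\qedhere
\]
\end{proof}

\subsection{Main result}\label{sec:mainresult}

For a box of side $n$ we take
\[
  \ell_n=\lambda^{-1}\log n,\qquad L=\ell_n\log^2\ell_n,\qquad \gamma_n=\kappa\ell_n=\frac d{d-1}\log n,
\]
and define scores and anchors with this $L$. Let $\mu_n=\min_{x\in[n]^d}\xi(x)$. Let $Z$ have the reflected Gumbel law $\pr(Z\leq t)=1-\exp(-e^t)$, $t\in\R$.

\begin{theorem}\label{thm:main}
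Let a droplet family satisfy Assumptions~\ref{as:nest}, \ref{as:rate} and \ref{as:growth}. For large $n$ there is a unique $a_n\in(0,1)$ with $n^d\theta(a_n)=1$, and $a_n\sim(\lambda/\log n)^{d-1}$. Moreover, the following statements hold as $n\to\infty$.
\begin{itemize}
\item[(i)] Put $u_n(t)=a_n(1+t/\gamma_n)$ and $\Lambda_n(t)=n^d\theta(u_n(t))$. Then $\log\Lambda_n(t)=(1+o(1))\,t$, uniformly in $|t|\leq\sqrt{\log n}$.
\item[(ii)] The point processes
\[
  N_n=\sum_{x\in[n]^d:\ x\text{ is an anchor}}\delta_{(x/n,\ \gamma_n(\xi(x)/a_n-1))}
\]
converge in distribution, in the vague topology on $[0,1]^d\times\R$, to a Poisson process with intensity $e^t\,\dx x\,\dx t$.
\item[(iii)] The variables $Z_n=\gamma_n(\mu_n/a_n-1)$ converge to $Z$ in distribution and with all moments. For every $K>0$ and all large $n$,
\begin{equation}\label{eq:tails}
  \pr(|Z_n|>t)\leq4e^{-t/2},\qquad 0\leq t\leq K\log\ell_n .
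\end{equation}
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{sec:proof}. By Theorem~\ref{thm:surplus}, the scale $\gamma_n$ has a concrete meaning: it is, to first order, the surplus of infected sites around a droplet at the critical density.

\section{Application: the critical window of bootstrap percolation}\label{sec:bootstrap}

\subsection{The two-neighbour model}

A \emph{rectangle} is a product of $d$ finite integer intervals. Let $\lo(R)$ be the number of sites on the longest side of $R$, and let $\cs(R)=|R|/\lo(R)$ be its smallest cross-section. Both quantities increase with $R$. A rectangle $R$ is \emph{spanned} by $\omega$ if the two-neighbour dynamics started from $\omega\cap R$ infects all of $R$. Put
\[
  \tau(R)=\min\{p:R\text{ is spanned by }\omega_p\},\qquad\text{so that}\quad\tau_n=\tau([n]^d).
\]
Let $D_m$ be the event that the origin lies in a spanned rectangle $R$ with $m\leq\lo(R)\leq3m$. This defines a droplet family. At most $(3m)^{2d}$ rectangles appear in the definition of $D_m$.

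\begin{theorem}\label{thm:bootstrap}
Let $d\geq2$. The family $(D_m)$ satisfies Assumptions~\ref{as:nest}, \ref{as:rate} and \ref{as:growth} with the constant $\lambda=\lambda_d$ from \eqref{eq:sharp}. Moreover, the following statements hold as $n\to\infty$.
\begin{itemize}
\item[(i)] The box is filled at the moment when the first droplet appears: for every $K>0$,
\[
  \pr(\tau_n\neq\mu_n)=O((\log n)^{-K}).
\]
\item[(ii)] The variables $\gamma_n(\tau_n/p_c(n)-1)$ converge to $Z-\log\log2$ in distribution and with all moments. In particular, \eqref{eq:intro} holds.
\item[(iii)] Let $w_n=\frac{d-1}{d}\lambda_d^{d-1}(\log n)^{-d}$. For fixed $0<\alpha<\beta<1$,
\[
  p_\beta(n)-p_\alpha(n)\sim w_n\log\frac{\log(1-\beta)}{\log(1-\alpha)},\qquad \Var\tau_n\sim\frac{\pi^2}{6}\,w_n^2 .
\]
\end{itemize}
\end{theorem}

Apart from \eqref{eq:sharp}, the proof uses three elementary facts about rectangles. They are standard \cite{AL,Hol}, and we include the arguments to fix the constants.

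\subsubsection*{Spanned rectangles}

\begin{lemma}[Aizenman and Lebowitz \cite{AL}]\label{lem:AL}
If $R$ is spanned and $1\leq m\leq\lo(R)$, then $R$ contains a spanned rectangle $R'$ with $m\leq\lo(R')\leq3m$.
\end{lemma}

\begin{proof}
Start from the infected sites of $R$, viewed as rectangles. As long as two rectangles are at graph distance at most $2$, replace them by the smallest rectangle containing both, which is again spanned. When no such pair is left, the union is stable under the dynamics, so the procedure ends with $R$. The first rectangle whose longest side is at least $m$ is either a single site or arises from two rectangles with all sides less than $m$. In both cases its longest side is at most $2m+1\leq3m$.
\end{proof}

\begin{lemma}\label{lem:thin}
If $p\leq1/2$ and $p\cs(R)\leq2$, then $\pr(\tau(R)\leq p)\leq2e^{-\lo(R)/512}$.
\end{lemma}

\begin{proof}
Cut $R$ into layers perpendicular to its longest side. If two adjacent layers contain no initially infected site, they are never infected, because each of their sites has at most one neighbour in the rest of $R$. For a given pair of layers this happens with probability $(1-p)^{2\cs(R)}\geq(1-p)^{4/p}\geq1/256$. There are $\lfloor\lo(R)/2\rfloor$ disjoint pairs.
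\end{proof}

From now on, let $\psi(b)=2d(b+1)e^{-b}$.

\begin{lemma}\label{lem:grow}
Let a rectangle $R$ be contained in a cube $H$. There is an increasing event $G(R,H)$, depending only on the sites of $H\setminus R$, with the following properties. If $R$ is spanned and $G(R,H)$ occurs, then $H$ is spanned. If $\lo(R)\geq\ell$ and $p\cs(R)\geq1$, then
\[
  \pr(\omega_p\in G(R,H))\geq e^{-\ell\psi(\lo(R)/\ell)} .
\]
\end{lemma}

\begin{proof}
Enlarge $R$ to $H$ by adding one layer at a time, always extending a side which is currently shortest. The layers are disjoint. Let $G(R,H)$ be the event that each of them contains an initially infected site. A layer along a face of an infected rectangle becomes fully infected as soon as it contains one infected site. This gives the first property.

Put $k=\lo(R)$, and consider a step at which the sides are $s_1\geq\dots\geq s_d$. We have $s_2\cdots s_d\geq\cs(R)\geq\ell^{d-1}$. Since $s_d$ is the smallest side,
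\[
  s_2\cdots s_{d-1}\geq(s_2\cdots s_d)^{(d-2)/(d-1)}\geq\ell^{d-2},
\]
where the product on the left is $1$ if $d=2$. So the new layer has at least $s_1\ell^{d-2}$ sites, and it is empty with probability at most $e^{-s_1/\ell}\leq e^{-\max(k,s_d)/\ell}$. Each value of $s_d$ occurs in at most $d$ steps. Using $1-u\geq e^{-2u}$ for $0\leq u\leq e^{-1}$, we obtain
\[
  \pr(\omega_p\in G(R,H))\geq\exp\Big(-2d\sum_{s\geq1}e^{-\max(k,s)/\ell}\Big)\geq\exp\big(-2d(k+\ell)e^{-k/\ell}\big).\qedhere
\]
\end{proof}

For admissible $(p,L)$ we have $L/\ell\geq\frac12\log^2\ell$. Hence
\begin{equation}\label{eq:negl}
  \ell\,\psi(L/\ell)\quad\text{is negligible.}
\end{equation}

\subsubsection*{Verification of the assumptions}

\begin{proposition}\label{prop:verify}
Assumptions~\ref{as:nest}, \ref{as:rate} and \ref{as:growth} hold with $\lambda=\lambda_d$.
\end{proposition}

\begin{proof}
Suppose that $\omega\in D_L$, and let $R\ni0$ be a corresponding spanned rectangle. Repeated use of Lemma~\ref{lem:AL} gives spanned rectangles $R\supset R_J\supset\dots\supset R_0$ with $m_j\leq\lo(R_j)\leq3m_j$. Any $x\in R_0$ satisfies Assumption~\ref{as:nest}.

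We turn to Assumption~\ref{as:rate}. Fix $\eps\in(0,\lambda)$, and let $p$ be small. For $n=\lceil e^{(\lambda+\eps)\ell}\rceil$, relation \eqref{eq:sharp} gives $p>p_c(n)$. By Lemma~\ref{lem:AL},
\[
  1/2\leq\pr(\tau_n\leq p)\leq n^dq_L(p).
\]
Hence $\log q_L(p)\geq-d(\lambda+\eps)\ell-O(1)$.

For the opposite bound, let $R$ maximize $\rho=\pr(\tau(R)\leq p)$ among rectangles with $L\leq\lo(R)\leq3L$. Then $q_L(p)\leq(3L)^{2d}\rho$. The bound just proved gives $\rho\geq e^{-C\ell}>2e^{-L/512}$, so that $p\cs(R)>2$ by Lemma~\ref{lem:thin}. Now take $n=\lfloor e^{(\lambda-\eps)\ell}\rfloor$, for which $p<p_c(n)$. The box $[n]^d$ contains $M=\lfloor n/(3L)\rfloor^d$ disjoint translates of $R$. Suppose that $M\rho\geq2$, and keep $\lceil2/\rho\rceil$ of them. With probability at least $1-e^{-2}$ one of these is spanned. By Lemma~\ref{lem:grow}, the expected number of them which are spanned while their growth event to $[n]^d$ fails is at most $3\ell\psi(L/\ell)$. In view of \eqref{eq:negl},
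\[
  \pr(\tau_n\leq p)\geq1-e^{-2}-o(1)>1/2,
\]
which contradicts $p<p_c(n)$. Thus $\rho<2/M$, and $\log q_L(p)\leq-d(\lambda-\eps)\ell+o(\ell)$. As $\eps$ is arbitrary, Assumption~\ref{as:rate} follows.

Finally, put $B_0=512(d\lambda+1)$ and let $B_0\ell\leq m\leq L$. Consider a rectangle $R\ni0$ with $m\leq\lo(R)\leq3m$. If $p\cs(R)\leq2$, then by Lemma~\ref{lem:thin} and Assumption~\ref{as:rate},
\[
  \pr(\tau(R)\leq p)\leq2e^{-(d\lambda+1)\ell}\leq q_L(p).
\]
Otherwise, choose a cube $H\supset R$ of side $\lfloor3L\rfloor$. If $H$ is spanned then $D_L$ occurs, so Lemma~\ref{lem:grow} gives
\[
  \pr(\tau(R)\leq p)\,e^{-\ell\psi(m/\ell)}\leq q_L(p).
\]
Summing over the at most $(3L)^{2d}$ rectangles proves Assumption~\ref{as:growth}.
\end{proof}

\subsubsection*{From the first droplet to the whole box}

\begin{proof}[Proof of Theorem~\ref{thm:bootstrap}]
By Proposition~\ref{prop:verify}, Theorem~\ref{thm:main} applies. For large $n$, Lemma~\ref{lem:AL} shows that $\mu_n\leq\tau_n$. Fix $K>0$ and put $p_\pm=u_n(\pm2K\log\ell_n)$. By \eqref{eq:tails},
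\begin{equation}\label{eq:outside}
  \pr(\mu_n\notin[p_-,p_+])\leq4\ell_n^{-K}.
\end{equation}
The pairs $(p_\pm,L)$ are admissible, and $p_+\sim p_-$. Write $q=q_L(p_+)$. Lemma~\ref{lem:anchor}(iii) and Theorem~\ref{thm:main}(i) show that $n^dq$ is at most a power of $\ell_n$.

Suppose that $p_-\leq\mu_n\leq p_+$ and $\tau_n>\mu_n$. There is a rectangle $R$ which meets $[n]^d$, with $L\leq\lo(R)\leq3L$ and $\tau(R)=\mu_n\leq p_+$. At least one of the following holds:
\begin{itemize}
\item[(a)] $R$ is not contained in $[n]^d$;
\item[(b)] $p_+\cs(R)\leq2$;
\item[(c)] $R\subset[n]^d$, $p_-\cs(R)\geq1$ and $\omega_{p_-}\notin G(R,[n]^d)$.
\end{itemize}
Indeed, otherwise the increasing event $G(R,[n]^d)$ would occur at density $\mu_n\geq p_-$, and the box would be spanned at that density.

At most $n^d(3L)^{2d}$ rectangles can play the role of $R$, and at most $2dn^{d-1}(3L)^{2d}$ of them satisfy (a). Each has $\pr(\tau(R)\leq p_+)\leq q$. In case (c), the events $\{\tau(R)\leq p_+\}$ and $\{\omega_{p_-}\notin G(R,[n]^d)\}$ depend on disjoint sets of labels. By Lemmas~\ref{lem:thin} and \ref{lem:grow}, with $\ell_-=\ell(p_-)$,
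\[
  \pr(p_-\leq\mu_n\leq p_+,\ \tau_n>\mu_n)\leq n^d(3L)^{2d}\Big(\frac{2dq}{n}+2e^{-L/512}+q\,\ell_-\psi(L/\ell_-)\Big).
\]
The right-hand side is negligible, by \eqref{eq:negl} and since $L/\log n\to\infty$. Together with \eqref{eq:outside}, this proves (i).

Put $Z_n'=\gamma_n(\tau_n/a_n-1)$. Both $|Z_n|$ and $|Z_n'|$ are at most $\gamma_n/a_n\leq C\ell_n^d$. So (i) and Theorem~\ref{thm:main}(iii) imply that $Z_n'$ converges to $Z$ in distribution and with all moments. The distribution function of $Z$ is continuous and strictly increasing, so quantiles converge too:
\[
  p_\alpha(n)=a_n\Big(1+\frac{\log(-\log(1-\alpha))+o(1)}{\gamma_n}\Big).
\]
The case $\alpha=1/2$ gives (ii). Since $a_n/\gamma_n\sim w_n$ and $\Var Z=\pi^2/6$, part (iii) follows as well.
\end{proof}

\subsection{Two variants}

\begin{remark}[torus]
Theorem~\ref{thm:bootstrap} also holds on $(\Z/n\Z)^d$. Identify its sites with $[n]^d$, so that its filling density is at most $\tau_n$. If the torus is filled, the procedure in Lemma~\ref{lem:AL} produces a spanned rectangle with longest side in $[L,3L]$. The probability that such a rectangle wraps around the boundary at density $p_+$ is negligible, as in case (a) above. Hence the filling density of the torus equals $\tau_n$ with probability $1-O((\log n)^{-K})$ for every $K$.
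\end{remark}

\begin{remark}[modified model]
In the modified planar model, a site becomes infected when it has an infected neighbour in each of the two coordinate directions. Holroyd \cite{Hol} proved \eqref{eq:sharp} for it, with the constant $\pi^2/6$. Lemma~\ref{lem:AL} holds if one merges rectangles at $\|\cdot\|_\infty$-distance at most $1$, and the proofs of Lemmas~\ref{lem:thin} and \ref{lem:grow} are unchanged. So Theorem~\ref{thm:bootstrap} holds for this model, with $w_n=\pi^2/(12\log^2n)$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We use the Chen--Stein bound of Arratia, Goldstein and Gordon \cite[Theorem~1]{AGG} in the following form. Let $(I_x)$ be a finite family of indicators. Suppose that each $I_x$ is independent of the family $(I_y)_{y\notin V_x}$, where $V_x\ni x$. Then $N=\sum_xI_x$ satisfies
\begin{equation}\label{eq:CS}
  \big|\pr(N=0)-e^{-\ex N}\big|\leq\sum_x\sum_{y\in V_x}\ex I_x\,\ex I_y+\sum_x\sum_{y\in V_x\setminus\{x\}}\ex[I_xI_y].
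\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Normalization.} Fix $\eps\in(0,1/3)$. For large $n$, all pairs $(p,L)$ with $|\ell(p)/\ell_n-1|\leq\eps$ are admissible. For such $p$, Assumption~\ref{as:rate} and Lemma~\ref{lem:anchor}(iii) give
\[
  \log(n^d\theta(p))=d\lambda(\ell_n-\ell(p))+o(\ell_n).
\]
This expression has opposite signs at the two ends of the range. The polynomial $\theta$ is nondecreasing and not constant, hence strictly increasing. So $a_n$ exists and is unique. Since $\eps$ is arbitrary, $\ell(a_n)\sim\ell_n$, that is, $a_n\sim(\lambda/\log n)^{d-1}$.

Uniformly in $|t|\leq\sqrt{\log n}$ we have $u_n(t)\sim a_n$. By Proposition~\ref{prop:rv},
\[
  \frac{\dx}{\dx t}\log\Lambda_n(t)=\frac{a_n}{\gamma_nu_n(t)}\,(\kappa+o(1))\,\ell(u_n(t))=1+o(1).
\]
Since $\Lambda_n(0)=1$, this proves (i).

\emph{Poisson convergence.} Let $|t|\leq\sqrt{\log n}$ and $q=q_L(u_n(t))$. Below, $\eps_n$ denotes a negligible sequence which does not depend on $t$ and may change between occurrences. Assumption~\ref{as:rate} and Lemma~\ref{lem:anchor}(iii) give
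\begin{equation}\label{eq:q}
  q\leq\eps_n,\qquad n^dq\leq CL^d\Lambda_n(t).
\end{equation}
For a Borel set $F\subset[0,1]^d\times(-\infty,t]$, write $N_n(F)=\sum_{x\in[n]^d}I_x$, where $I_x$ indicates that $x$ is an anchor whose point lies in $F$. By Lemma~\ref{lem:anchor}(i) we may take $V_x=Q_{18L}(x)\cap[n]^d$ in \eqref{eq:CS}. Clearly $\ex I_x\leq q$. If $0<\|x-y\|_\infty\leq6L$, then $I_xI_y=0$. If $\|x-y\|_\infty>6L$, then $\ex[I_xI_y]\leq q^2$, by independence of the two scores. Thus \eqref{eq:CS} and \eqref{eq:q} yield
\begin{equation}\label{eq:void}
  \big|\pr(N_n(F)=0)-e^{-\ex N_n(F)}\big|\leq2n^d|Q_{18L}|\,q^2\leq\eps_n\Lambda_n(t).
\end{equation}
If $F$ is a finite union of bounded rectangles in $[0,1]^d\times\R$, then stationarity and (i) give $\ex N_n(F)\to\int_Fe^s\,\dx x\,\dx s$. By \eqref{eq:void}, the void probabilities of such sets converge to those of the Poisson process. Convergence of these means and void probabilities implies (ii), by Kallenberg's criterion \cite[Proposition~3.22]{Res}.

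\emph{The minimum.} Take $F=[0,1]^d\times(-\infty,t]$, so that $\ex N_n(F)=\Lambda_n(t)$. If $N_n(F)\geq1$, then $Z_n\leq t$. Conversely, suppose that $Z_n\leq t$ and $N_n(F)=0$. Then either the event in Lemma~\ref{lem:anchor}(ii) occurs for some $x\in[n]^d$, or a site outside $[n]^d$ and within distance $6L$ of it has score at most $u_n(t)$. By \eqref{eq:q}, the probability of this is at most
\[
  n^d|Q_{12L}|\,q^2+CLn^{d-1}q\leq\eps_n\Lambda_n(t).
\]
Combining this with \eqref{eq:void}, we get
\begin{equation}\label{eq:final}
  \big|\pr(Z_n\leq t)-(1-e^{-\Lambda_n(t)})\big|\leq\eps_n\Lambda_n(t),\qquad|t|\leq\sqrt{\log n}.
\end{equation}
By (i), $Z_n$ converges to $Z$ in distribution.

Now fix $K$ and let $0\leq t\leq K\log\ell_n$. For large $n$, part (i) gives $\Lambda_n(-t)\leq e^{-t/2}$ and $e^{t/2}\leq\Lambda_n(t)\leq\ell_n^{2K}$. Hence \eqref{eq:final} implies
\[
  \pr(Z_n\leq-t)\leq2e^{-t/2},\qquad \pr(Z_n>t)\leq\exp(-e^{t/2})+\eps_n\ell_n^{2K}\leq2e^{-t/2},
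\]
which proves \eqref{eq:tails}. Finally, $|Z_n|\leq\gamma_n/a_n\leq C\ell_n^d$. For an integer $k\geq1$, applying \eqref{eq:tails} with $K=2dk$ gives
\[
  \ex|Z_n|^k\leq4k\int_0^\infty t^{k-1}e^{-t/2}\,\dx t+4(C\ell_n^d)^k\ell_n^{-dk}.
\]
So every moment of $Z_n$ is bounded in $n$, and all moments converge.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL}
M.~Aizenman and J.~L. Lebowitz.
\newblock Metastability effects in bootstrap percolation.
\newblock {\em J. Phys. A}, 21:3801--3813, 1988.

\bibitem{Aldous}
D.~Aldous.
\newblock {\em Probability Approximations via the Poisson Clumping Heuristic}.
\newblock Springer, New York, 1989.

\bibitem{AGG}
R.~Arratia, L.~Goldstein, and L.~Gordon.
\newblock Two moments suffice for Poisson approximations: the Chen--Stein method.
\newblock {\em Ann. Probab.}, 17:9--25, 1989.

\bibitem{BB}
J.~Balogh and B.~Bollob\'as.
\newblock Sharp thresholds in bootstrap percolation.
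\newblock {\em Physica A}, 326:305--312, 2003.

\bibitem{BBDM}
J.~Balogh, B.~Bollob\'as, H.~Duminil-Copin, and R.~Morris.
\newblock The sharp threshold for bootstrap percolation in all dimensions.
\newblock {\em Trans. Amer. Math. Soc.}, 364:2667--2701, 2012.

\bibitem{BBM}
J.~Balogh, B.~Bollob\'as, and R.~Morris.
\newblock Bootstrap percolation in three dimensions.
\newblock {\em Ann. Probab.}, 37:1329--1380, 2009.

\bibitem{BMP}
B.~Basrak, I.~Molchanov, and H.~Planini\'c.
\newblock Extremal behavior of stationary marked point processes.
\newblock arXiv:2210.01474, 2022.

\bibitem{BP}
B.~Basrak and H.~Planini\'c.
\newblock Compound Poisson approximation for regularly varying fields with application to sequence alignment.
\newblock {\em Bernoulli}, 27:1371--1408, 2021.

\bibitem{DZ}
A.~Dembo and O.~Zeitouni.
\newblock {\em Large Deviations Techniques and Applications}.
\newblock Springer, New York, second edition, 1998.

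\bibitem{FK}
E.~Friedgut and G.~Kalai.
\newblock Every monotone graph property has a sharp threshold.
\newblock {\em Proc. Amer. Math. Soc.}, 124:2993--3002, 1996.

\bibitem{GH}
J.~Gravner and A.~E. Holroyd.
\newblock Slow convergence in bootstrap percolation.
\newblock {\em Ann. Appl. Probab.}, 18:909--928, 2008.

\bibitem{HM}
I.~Hartarsky and R.~Morris.
\newblock The second term for two-neighbour bootstrap percolation in two dimensions.
\newblock {\em Trans. Amer. Math. Soc.}, 372:6465--6505, 2019.

\bibitem{Hol}
A.~E. Holroyd.
\newblock Sharp metastability threshold for two-dimensional bootstrap percolation.
\newblock {\em Probab. Theory Related Fields}, 125:195--224, 2003.

\bibitem{Res}
S.~I. Resnick.
\newblock {\em Extreme Values, Regular Variation, and Point Processes}.
\newblock Springer, New York, 1987.

\end{thebibliography}

\end{document}
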